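\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\hL}{\widehat L}
\newcommand{\hW}{\widehat W}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Map}{Map}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Configuration Spaces and Whitney Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A link maps cyclohedra into compactified configuration spaces, and slice discs extend these maps over the configuration spaces of the discs. We determine what such an extension says. An immersed surface in a $4$-manifold lifts to stage $n+1$ of the embedding calculus tower if and only if it is regularly homotopic to one supporting a {\em Whitney tower} of order $n$. The proof also gives a complete homotopy theoretic criterion for pulling surfaces apart in a $4$-manifold.
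\end{abstract}

\maketitle

%
%
\section{Introduction}

A knot carries configurations of points on the circle to configurations of points in space. Once collisions are allowed, the configurations on the circle form copies of the cyclohedron, up to rotation, and Bott and Taubes \cite{bt} obtained knot invariants by integrating over them. Devadoss \cite{dev} glued these polytopes into an aspherical manifold and raised the question of their wider role in knot theory. The homotopy theory of such maps between configuration spaces is the {\em embedding calculus} of Goodwillie and Weiss \cite{wei,gw}, whose stage $T_n$ follows at most $n$ points at a time. For classical knots it is closely tied to finite type invariants \cite{bcss,bcks,kos}.

We go up one dimension. If a link bounds disjoint discs in the $4$-ball, its maps of cyclohedra extend over the configuration spaces of the discs. What does the existence of such an extension say about the link? More generally, what do configuration spaces know about removing the double points of a surface in a $4$-manifold? The convergence theorem of the calculus \cite{gw,gk} needs codimension three and does not apply. On the geometric side, the failure of the Whitney trick is measured by the {\em Whitney towers} of Schneiderman and Teichner \cite{st1}. Our main result, Theorem~\ref{t:main}, matches the two theories in every order, for all compact oriented surfaces and $4$-manifolds:

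\begin{quote}
{\em An immersion lifts to $T_{n+1}$ if and only if it is regularly homotopic to one supporting a Whitney tower of order $n$.}
\end{quote}

\noindent In fact every component of every stage has a geometric representative (Theorem~\ref{t:real}). It follows that configuration spaces decide exactly when surfaces in a $4$-manifold can be made disjoint, the problem studied in \cite{st2}. It also follows that the Arf invariant is the only obstruction to slicing a knot which any finite stage can see.

The case $n=1$ is classical double point theory; compare \cite{dax}. Munson \cite{mun} studied the third stage in high dimensions. The closest work we know is by Arone and Krushkal \cite{ak}. For $2$-complexes in $\R^4$, they match the first obstruction beyond van Kampen's with one defined by Whitney discs, and conjecture a match in higher orders.

The proof has a global part and a local part. Globally, singularities behave like charged particles in a configuration space of the surface, and we gather them into one cell. Locally, we cancel them by a movie of tangles in a handlebody. Several ideas are borrowed from dimension three. That Brunnian moves are invisible to the lower stages is due to Budney, Conant, Koytcheff, and Sinha \cite{bcks}. Reading a layer through one strand moving in the complement of the others is the method of Kosanovi\'c \cite{kos}. The proof of Lemma~\ref{l:brun} adapts the argument for Brunnian links given by Habiro \cite{hab2} and by Miyazawa and Yasuhara \cite{my}.

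%
%
\section{Two Towers}

\subsection{}
Throughout, $X$ is a compact, connected, oriented smooth $4$-manifold, and $\Sigma$ is a compact oriented surface with $k$ components. If $\Sigma$ has boundary, a neat embedding of a collar is fixed. Maps of $\Sigma$ agree with it near $\partial\Sigma$, and open subsets of $\Sigma$ are understood to contain $\partial\Sigma$. For an open set $U$, let $E(U)$ be the space of embeddings $U\to X$. Equivalences and contractibility are meant in the weak sense.

The {\em degree} of a finite set of points or discs in the interior of $\Sigma$ is the vector $d\in\N^k$ counting them by component, and $|d|$ is their total number. A {\em range} is a finite set $\Lambda\subset\N^k$ which is closed under decreasing coordinates and contains every $d$ with $|d|\le1$.

\begin{defn}
For a range $\Lambda$, put
$$T_\Lambda(U)=\holim_{O\subset U}\,E(O),$$
where $O$ runs over the disjoint unions of a collar and a set of open discs with degree in $\Lambda$. We write $T_\Lambda$ for $T_\Lambda(\Sigma)$, and $T_n$ when $\Lambda=\{d:|d|\le n\}$.
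\end{defn}

\noindent The stage $T_1$ is the space of immersions \cite{wei}. An immersion {\em lifts} to $T_n$ if its component is in the image of $\pi_0T_n$.

\begin{rem}
A point of $T_n$ may be pictured as a compatible system of maps from the compactified configuration spaces of at most $n$ points in $\Sigma$ to those of $X$, with tangential data \cite{tur,bw}. Along $\partial\Sigma$ these are the maps of Bott and Taubes. We will only use the definition above.
\end{rem}

\subsection{} \label{ss:facts}
A {\em sieve} is a family $\cU$ of open sets which is closed under passing to open subsets. A sieve of subsets of $U$ is a {\em $\Lambda$-cover} of $U$ if every finite subset of $U$ with degree in $\Lambda$ lies in a member. We write $\tfib$ for the total homotopy fiber of a cube of spaces. Three standard facts are needed.

\medskip
\noindent{\bf (A)} If $\cU$ is a $\Lambda$-cover of $U$, then $T_\Lambda(U)\to\holim_\cU T_\Lambda$ is an equivalence.

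\medskip
\noindent{\bf (B)} Let $\Lambda$ and $\Lambda'=\Lambda\sqcup\{d\}$ be ranges, with $|d|=n+1$, and let $x\in T_{\Lambda'}$. Let $C(U)$ be the space of unordered configurations of degree $d$ in $U$, and put $C=C(\Sigma)$. There is a fibration over $C$, with a preferred section, having the following property. Naturally in $U$, the homotopy fiber of $T_{\Lambda'}(U)\to T_\Lambda(U)$ at $x$ is the space of sections over $C(U)$ which are preferred near the fat diagonal and near $\partial\Sigma$. The point $x$ corresponds to the preferred section. The fiber $F$ of the fibration is the total fiber of the cube $T\mapsto\Conf_T(X)$, for $T\subset\{0,\dots,n\}$.

\medskip
\noindent{\bf (C)} Suppose all square faces of an $r$-cube are homotopy pushouts, and the maps leaving its initial vertex are $k_1,\dots,k_r$-connected. Then its total fiber is $\sum(k_i-1)$-connected.

\medskip
The first two are due to Weiss \cite{wei}; see also \cite{bw}. For a general range one uses the multivariable version \cite{m-v}, since $T_\Lambda$ is the homotopy limit of the multivariable stages indexed by $\Lambda$. They hold as well for an open subset in place of $\Sigma$, and for link maps in place of embeddings. The third is the higher Blakers--Massey theorem \cite[Theorem 2.3]{goo}.

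Two consequences will be used. Applying (C) to the complements of $n$ points in $X$ shows that $F$ is $2n$-connected. And if $\cU$ is a $\Lambda$-cover of $\Sigma$, then the fiber of $\holim_\cU T_{\Lambda'}\to T_\Lambda$ at $x$ is the space of sections, as in (B), over $\bigcup_{U\in\cU}C(U)$.

\subsection{}
We recall the second tower from \cite{st1,cst2}. A generic immersion of $\Sigma$ has order zero. An intersection point between surfaces of orders $i$ and $j$ has order $i+j$, and a Whitney disc pairing two points of order $m$ has order $m+1$.

\begin{defn}
A {\em Whitney tower of order $n$} is a generic immersion together with framed Whitney discs, having disjointly embedded boundaries, which pair all intersection points of order less than $n$.
\end{defn}

\begin{thm} \label{t:main}
Let $n\ge1$. An immersion $f:\Sigma\to X$ lifts to $T_{n+1}$ if and only if it is regularly homotopic to an immersion supporting a Whitney tower of order $n$.
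\end{thm}

%
%
\section{Tangles in Handlebodies}

\subsection{}
Let $\tau=J_0\cup\dots\cup J_n$ be a tangle of arcs in a connected orientable $3$-manifold $V$. Call it {\em trivial} if $V$ is obtained from a tubular neighborhood of $\tau$ by attaching $1$-handles away from the endpoints. We call $J_0$ the {\em root}. For $S\subset\{1,\dots,n\}$, let $V_S$ be the complement in $V$ of the arcs $J_i$ with $i\ge1$ and $i\notin S$. When $\tau$ is trivial, $V_S$ has the homotopy type of a graph. Isotopies and homotopies of arcs fix their ends.

\begin{lem} \label{l:hatcher}
The component of a trivial tangle, or of any of its subtangles, in the space of embeddings into $V$ is contractible. So is the component of $J_0$ in the space of embedded arcs in $V_S$.
\end{lem}

\begin{proof}
The group of diffeomorphisms of a handlebody fixing the boundary is contractible. Its higher homotopy groups vanish by \cite[Theorem 2]{hat2}, which rests on \cite{hat1}, and it is connected, as one sees by cutting along discs. Both $V$ and the exterior of the subtangle are handlebodies. By isotopy extension, the component of the subtangle in the space of framed embeddings is contractible.

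Forgetting the framings has homotopy discrete fibers. No isotopy changes a framing, since it is measured by a linking number once $V$ is embedded in $S^3$. This gives the first claim. The second follows from the fibration which forgets the root.
\end{proof}

\subsection{}
Let $\Delta$ be a $2$-disc, and let $\Delta\times[0,1]\subset V$ be a cylinder meeting a tangle in vertical strands. A {\em braid move} replaces these strands by a pure braid. A {\em subbraid} is what remains after deleting some strands.

\begin{defn}
For $I\subset\{1,\dots,n\}$, an {\em $I$-move} is a braid move whose strands lie on $J_0$ and on the $J_i$ with $i\in I$, such that every nontrivial subbraid has at least two strands on $J_0$ and at least one on each $J_i$ with $i\in I$.
\end{defn}

\begin{lem} \label{l:brun}
Let $\tau$ be trivial and let $\alpha$ be an embedded arc in $V_\emptyset$. Suppose $\alpha$ is homotopic to $J_0$ in $V_\emptyset$ and isotopic to $J_0$ in every $V_{\{i\}}$. Then $\alpha$ is obtained from $J_0$ by one $\{1,\dots,n\}$-move, in which only strands of the root move, followed by an isotopy in $V_\emptyset$.
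\end{lem}

\begin{proof}
We first note, as in \cite{sta,hab1}, that a sequence of $I$-moves and isotopies can be replaced by one $I$-move followed by an isotopy. Isotopies can be postponed by isotopy extension. Given two successive moves, shrink the second cylinder to a neighborhood of a tree. Push this tree off the middle disc of the first cylinder, and then out of that cylinder along its strands. The cylinders are now disjoint, and a band joins them side by side into one. A subbraid of the result is nontrivial only if one of its two parts is, so we have an $I$-move.

Put $\tau'=\alpha\cup J_1\cup\dots\cup J_n$. We show by induction on $I$ that $\tau'$ is obtained from $\tau$ by an $I$-move and an isotopy. A generic homotopy from $J_0$ to $\alpha$ consists of isotopies and crossing changes of the root with itself. These crossing changes are $\emptyset$-moves, which starts the induction.

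Suppose an $I$-move in a cylinder $\beta$ produces $\tau'$, and let $i\notin I$. The arc $J_i$ and an arc in $\partial V$ bound a disc $G$ missing the rest of $\tau$. Shrink $\beta$ to a neighborhood of a tree, and pass its edges across $J_i$ finitely many times to get a cylinder $\beta'$ missing $G$. Let $\tau''$ result from the same braid placed in $\beta'$. If $J_i$ is deleted, then $\tau''$ is isotopic to $\tau'$, and hence to $\tau$. Removing a neighborhood of $G$ leaves a copy of $V$, so this isotopy can be chosen to miss $G$. Therefore $\tau''$ is isotopic to $\tau$.

Now consider one passage across $J_i$. A slightly larger cylinder, with one more strand lying on $J_i$, contains the cylinders before and after the passage, over two subdiscs. In it we get two braids $b_1$ and $b_2$. Both satisfy the subbraid condition for $I$, and they agree once the new strand is deleted. So $b_1b_2^{-1}$ defines an $(I\cup\{i\})$-move. Such moves thus lead from $\tau''$ to $\tau'$, completing the induction.

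Finally, the strands on $J_1,\dots,J_n$ form a trivial subbraid, so they may be taken straight. The subsequent isotopy moves $J_1\cup\dots\cup J_n$ around a loop, which contracts by Lemma~\ref{l:hatcher}. Hence the isotopy can be chosen to fix these arcs.
\end{proof}

%
%
\section{Boxing by Braids}

\subsection{}
The two towers will be compared through a third kind of object.

\begin{defn}
A {\em box} for an immersion $g:\Sigma\to X$ is a ball $\Delta\times D^2$ in the interior of $X$ whose preimage is a union of disjoint discs, the {\em feet}. Each foot maps onto the graph of a function $D^2\to\operatorname{int}\Delta$, called a {\em sheet}. The sheets must be disjoint over $\partial D^2$, where they form a pure braid. A {\em boxed surface} is an immersion with finitely many disjoint boxes containing all its multiple points. It is {\em $\Lambda$-trivial} if every subbraid whose feet have degree in $\Lambda$ is trivial.
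\end{defn}

\begin{exmp}
A transverse double point lies in a box with two sheets, whose braid closes to the Hopf link. The trace of a braid move in $V\times[0,1]$ is an immersion with one box.
\end{exmp}

Let $\cU_g$ be the sieve of open sets $U$ such that, in each box, the feet meeting $U$ give a trivial subbraid. A {\em resolution} over $U\in\cU_g$ replaces the sheets of these feet by disjoint graphs with the same boundary values. Since the configuration spaces of $\Delta$ are aspherical, the space $R(U)$ of resolutions is contractible. It comes with a map $R(U)\to E(U)$, natural in $U$.

Any natural map to $E$ from contractible spaces defined on a sieve $\cU$ gives a point of $\holim_\cU E$, up to contractible choice. A factorization $R\to R'\to E$ gives a preferred path between the two points. We say that boxed surfaces {\em agree over $\cU$} when their points are joined by a path in $\holim_\cU E$.

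If $g$ is $\Lambda$-trivial, then $\cU_g$ is a $\Lambda$-cover, and (A) yields a point $[g]\in T_\Lambda$. Its image in $T_1$ is the regular homotopy class of $g$. Indeed, both $g$ and its resolutions lie in the contractible space of all fillings by graphs, and these are immersions.

\begin{thm} \label{t:real}
For any range $\Lambda$, every component of $T_\Lambda$ contains the point $[g]$ of a $\Lambda$-trivial boxed surface.
\end{thm}

\noindent This is proved in \S\ref{s:climb}.

\subsection{}
Two operations leave the component of $[g]$ unchanged. The first is {\em sliding}, which replaces $g$ by $g\circ h_t^{-1}$ for an isotopy $h_t$ of $\Sigma$. Over a short time the feet stay inside slightly larger discs, and the surfaces agree over the sieve defined by these larger discs.

The second is {\em splitting}. Call a nontrivial braid {\em Brunnian} if all its proper subbraids are trivial.

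\begin{lem} \label{l:split}
A boxed surface $g$ agrees over $\cU_g$ with one all of whose braids are Brunnian. The new feet lie inside the old ones.
\end{lem}

\begin{proof}
Let $b$ be the braid of a box, and let $T$ be a minimal set of strands with nontrivial subbraid. Place a copy $b_T$ of this Brunnian subbraid over a subdisc $\Delta_T$ containing only the points of $T$. Then $b_T^{-1}b$ is trivial on $T$, and on every set of strands on which $b$ is trivial. Repeating this, we write $b$ as a product of Brunnian braids $b_T$, where $b$ is nontrivial on each $T$ that occurs.

Redraw the sheets so that they are disjoint except over small discs $A_T\subset D^2$, one for each factor. Over $A_T$ the sheets of $T$ lie in $\Delta_T$ with boundary $b_T$, and the others are constant. The new boxes are $\Delta_T\times A_T$. For $U\in\cU_g$, resolve in each new box all sheets whose old feet meet $U$. This is a contractible space of choices, and it maps to both the old and the new resolutions.
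\end{proof}

\subsection{}
We can now explain how the main theorem follows.

\begin{proof}[Proof of Theorem~\ref{t:main}, assuming Theorem~\ref{t:real}]
Suppose $f$ lifts to $T_{n+1}$. By Theorem~\ref{t:real} and Lemma~\ref{l:split}, it is regularly homotopic to a boxed surface whose braids are Brunnian on at least $n+2$ strands. The boundary of each box then meets the surface in a Brunnian link with at least $n+2$ components. Such a link is $C_{n+1}$-equivalent to the unlink \cite{hab2,my}, and so it bounds discs supporting a Whitney tower of order $n$ in the $4$-ball \cite{cst3}. Replace the sheets by these discs. The regular homotopy class is unchanged, since an immersed disc in the $4$-ball with fixed boundary is classified by its signed number of double points, which is zero for both.

Conversely, suppose $f$ supports a tower of order $n$. After finger moves and Whitney moves the tower is {\em split} \cite{st1,cst2}. This means in particular that all double points lie in disjoint $4$-balls, one for each unpaired intersection. Each ball meets the surface in at least $n+2$ discs, each embedded, which bound an iterated Bing double of the Hopf link \cite{cst2,cst3}. This link is the closure of a string link obtained from the trivial one by a tree clasper having one leaf on each strand. Deleting any strand makes the string link trivial \cite{hab1}.

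Write the ball as $D^3\times[0,1]$, with the trivial string link at time $0$ and this one at time $1$. If an open set misses one of the discs, the isotopies between the corresponding subtangles form a contractible space by Lemma~\ref{l:hatcher}. Their traces are embeddings. The open sets which miss a disc in every ball form a cover as in (A), so we obtain a point of $T_{n+1}$. Its image in $T_1$ fills each component of each link by an embedded disc, and is therefore the class of $f$.
\end{proof}

%
%
\section{Complements and Lassos}

\subsection{}
Let $N$ be a connected finite complex with finitely many loops, each colored by one of $1,\dots,r$, where $r\ge1$. Let $N_S$ result from attaching $2$-cells along the loops with colors in $S$. A {\em lasso} follows a path from the base point to one of these loops, goes around it, and returns. A finite set of lassos defines a map of cubes $R_\bullet\to N_\bullet$, where $R_\emptyset$ is a wedge of circles. Each $R_S$ is aspherical, so $\pi_1\tfib R_\bullet$ is the group of {\em Brunnian words}. These are the words in the lassos which become trivial when the letters of any one color are erased.

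\begin{lem} \label{l:lasso}
Every element of $\pi_1\tfib N_\bullet$ is represented by a Brunnian word in finitely many lassos.
\end{lem}

\begin{proof}
Take one lasso $m$ for each colored loop, and add uncolored circles to get a wedge $R\to N$ which is onto on $\pi_1$. The $(r+1)$-cube $R_\bullet\to N_\bullet$ satisfies (C) with every $k_i=1$. Its total fiber is connected, so the given element comes from a word $w\in\pi_1R$ killed by erasing any one color.

In particular $w$ lies in the normal closure of the colored letters. This subgroup is freely generated by the lassos $umu^{-1}$, with $u$ a word in the uncolored letters. Erasing a color acts on it by erasing the lassos of that color. So $w$ is a Brunnian word in finitely many of them.
\end{proof}

\subsection{} \label{ss:local}
Let $\Lambda'=\Lambda\sqcup\{d\}$ be ranges with $|d|=n+1\ge2$. Choose disjoint closed discs $D_0,\dots,D_n\subset\Sigma$ which together have degree $d$. They determine a cell $P=D_0\times\dots\times D_n$ of top dimension in $C$. Write $D_S=\bigcup_{i\in S}D_i$, and let $\cV$ be the sieve of open sets missing at least one $D_i$. It is a $\Lambda$-cover. A homotopy limit over $\cV$ is the same as one over the sets $\Sigma\setminus D_S$ with $S\ne\emptyset$.

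For open subsets $U_i$ of small neighborhoods of the $D_i$, let $L(U_0,\dots,U_n)$ be the space of {\em link maps}, that is, maps $U_i\to X$ with pairwise disjoint images. Its multilinear approximation is
$$\hL(U_0,\dots,U_n)=\holim\,L(O_0,\dots,O_n),$$
where each $O_i\subset U_i$ is empty or a disc. Restriction gives a natural map $T_{\Lambda'}\to\hL$.

\begin{lem} \label{l:local}
Let $U$ be an open set containing the $D_i$, and let $A$ be a union of disjoint closed discs inside $D_0$, possibly empty. On the cube $S\mapsto U\setminus(A\cup D_S)$, the map $T_{\Lambda'}\to\hL$ induces an equivalence of total fibers at any base point. Both are the space of sections over $(D_0\setminus A)\times D_1\times\dots\times D_n$ which are fixed on $\partial P$.
\end{lem}

\begin{proof}
By (A), the functor $T_\Lambda$ takes this cube to one with contractible total fiber. Only the layer of degree $d$ contributes, and (B) gives the stated space of sections. In the same way, only the layer of degree $(1,\dots,1)$ contributes to $\hL$. The map between these layers is an equivalence on fibers, since $F$ is the same for embeddings and link maps.
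\end{proof}

\subsection{}
Suppose now that a map $g$ embeds neighborhoods of $D_1,\dots,D_n$ disjointly. For subsets $Y_i$ of these neighborhoods, put
$$W(Y_1,\dots,Y_n)=X\setminus g(Y_1\cup\dots\cup Y_n),$$
and let $\hW$ be the multilinear approximation of $W$. As usual, we do not distinguish a compact subcomplex from a thin regular neighborhood of it. There is a fiber sequence over $g$,
\begin{equation} \label{e:fiber}
\Map\bigl(U_0,\hW(U_1,\dots,U_n)\bigr)\to\hL(U_0,\dots,U_n)\to\hL(\emptyset,U_1,\dots,U_n),
\end{equation}
obtained by taking homotopy limits of the fibrations which forget one point of a configuration. The base does not involve $U_0$, so it can be ignored in any cube with a $D_0$ direction.

For $S\subset\{1,\dots,n\}$, let $W_S$ and $\hW_S$ be the values obtained by taking $Y_i=\partial D_i$ for $i\in S$ and $Y_i=D_i$ otherwise. Thus $W_S$ is $W_\emptyset$ with a $2$-cell attached along a meridian of each $g(D_i)$, $i\in S$.

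\begin{lem} \label{l:two}
The map $\tfib W_\bullet\to\tfib\hW_\bullet$ is $2$-connected.
\end{lem}

\begin{proof}
For either functor and a pair $Y\supset Y'$ of subsets of the disc, let $\Phi(Y,Y')$ be the total fiber of the $n$-cube obtained by using $Y$ or $Y'$ in each $D_i$. Write $S^1=D^1_+\cup D^1_-$ and $S^0=\{p,q\}$. There are natural maps
$$\Phi(D^2,S^1)\simeq\Omega^n\Phi(S^1,D^1_-)\longrightarrow\Omega^n\Phi(D^1_+,S^0)\simeq\Omega^{2n}\Phi(S^0,p)\longrightarrow\Omega^{2n}\Phi(q,\emptyset).$$
The two equivalences hold because the inclusions $D^1_-\subset D^2$ and $p\in D^1_+$ induce equivalences in each variable.

For $\hW$ both arrows are equivalences, by excision in each variable. For $W$, before looping, each arrow compares two faces of an $(n+1)$-cube as in (C). In the first cube every direction fills in open arcs, so $k_i=2$. In the second every direction fills in points, so $k_i=3$. The maps are thus $(n+2)$-connected and $(2n+3)$-connected, and after looping they are $2$-connected and $3$-connected. At the right end $W$ and $\hW$ agree, which proves the lemma.
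\end{proof}

%
%
\section{Climbing the Tower} \label{s:climb}

\subsection{}
We prove Theorem~\ref{t:real} by adding one degree at a time to the range. For the smallest range, any generic immersion is a suitable boxed surface. So let $\Lambda'=\Lambda\sqcup\{d\}$ with $|d|=n+1\ge2$, and let $x\in T_{\Lambda'}$. By induction there is a $\Lambda$-trivial boxed surface $g$ and a path in $T_\Lambda$ from $[g]$ to the image of $x$. Whenever $g$ is changed to a surface agreeing with it over a $\Lambda$-cover, we extend this path accordingly.

Let $Z\subset C$ be the set of configurations lying in no member of $\cU_g$. It is a finite union of disjoint cells, each a product of $n+1$ feet of one box. By \S\ref{ss:facts}, the surface and the path determine a section $s$ over $C\setminus Z$.

The manifold $C$ is connected, oriented, and of dimension $2n+2$, and the fiber $F$ is $2n$-connected. Let $\pi$ be the local system $\pi_{2n+1}F$. The first obstruction to deforming $s$ to the preferred section has cohomological degree $2n+1$, relative to the fat diagonal and $\partial\Sigma$. By Lefschetz duality it is a class
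$$c\in H_1(C,Z;\pi).$$
Its boundary assigns to each cell of $Z$ the class of $s$ on a surrounding sphere, which we call the {\em charge} of the cell. Opposite charges can be created at will.

\begin{lem} \label{l:create}
Let $D_0,\dots,D_n$ be as in \S\ref{ss:local}, missing all feet of $g$, and let $u$ be an element of $\pi$ over $P$. There is a boxed surface $g'$, agreeing with $g$ over $\cU_g\cap\cV$, which has two more boxes with feet in the $D_i$. Both new braids become trivial when the strands from any one $D_i$ are deleted, and the cells of the first new box have total charge $u$.
\end{lem}

\begin{proof}
Let $A=A'\cup A''$ consist of two small nearby discs inside $D_0$. The surface $D_0\setminus A$ is a collar of $\partial D_0$ with one $1$-handle attached. So the sections over $(D_0\setminus A)\times D_1\times\dots\times D_n$ which equal $s$ on $\partial P$ are classified by $\pi_{2n+1}F$, through their total charge around $A'\times D_1\times\dots\times D_n$.

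Apply Lemma~\ref{l:local}, with $U$ the complement of the feet of $g$. By \eqref{e:fiber}, the space of these sections is $\Omega\tfib\hW_\bullet$. By Lemmas~\ref{l:two} and~\ref{l:lasso}, the component belonging to $u$ is represented by a Brunnian word $w$ in lassos from $g(D_0)$ to $g(D_1),\dots,g(D_n)$.

By general position, the tails of the lassos are disjoint arcs missing the surface and its boxes. Join a normal disc of $g(D_0)$ to the meridian discs by bands along the tails. We get a disc $\Delta$ with a neighborhood $\Delta\times D^2$ which meets the surface in constant sheets. We may assume that the foot in $D_0$ contains $A$. Replace its sheet by the graph of a map $D^2\to\Delta$ which is unchanged near the boundary, avoids the other sheets outside $A$, and runs through $w$ around $A'$ and through $w^{-1}$ around $A''$.

The new boxes are $\Delta\times A'$ and $\Delta\times A''$. Since $w$ is Brunnian, over $\cU_g\cap\cV$ the old and new surfaces lie in one contractible space of resolutions of $\Delta\times D^2$. The resulting point of $\Omega\tfib\hW_\bullet$ is the one given by $w$.
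\end{proof}

\subsection{}
When all braids are Brunnian, call a box {\em critical} if its feet have degree $d$. The remaining boxes have degree outside $\Lambda'$. The global part of the argument is the following.

\begin{prop} \label{p:gather}
We may assume that all braids are Brunnian and that there are discs $D_0,\dots,D_n$ as in \S\ref{ss:local} with these properties. Each critical box has one foot in each $D_i$, the other boxes have no feet in any $D_i$, and $x$ is joined to the point defined by $g$ by a path in $\holim_\cV T_{\Lambda'}$.
\end{prop}

\begin{proof}
Choose any such discs. By splitting and sliding, we can put the feet in the stated position. Then $Z\subset P$, and we consider the image of $c$ in $H_1(C,P;\pi)$. This group is generated by elements $\gamma\otimes u$, where $\gamma$ is a loop based in $P$ and $u\in\pi$.

To change $c$ by such an element, apply Lemma~\ref{l:create} with smaller discs inside the $D_i$. This does not alter $s$ outside $P$. For each $i$, enclose the feet in $D_i$ of the first new box in a disc $D_i'\subset D_i$ missing all other feet. The cell $P'=\prod D_i'$ has total charge $u$.

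Represent $\gamma$ by a motion of $n+1$ points in $\Sigma$ which avoids the other feet. Slide the discs $D_i'$ along this motion, keeping the other feet fixed. The section varies continuously off the moving set $Z$, so the relative cycle $c$ is carried along by the induced isotopy of $C$. Its endpoint at $P'$ is dragged around $\gamma$, and its other endpoints stay in $P$. Hence $c$ changes by $\pm\gamma\otimes u$, and at the end $Z$ is again inside $P$.

After finitely many such steps $c$ vanishes in $H_1(C,P;\pi)$. Split the new boxes, and slide the feet of the noncritical ones out of the $D_i$ while fixing the critical feet. Neither operation changes this class. The only further obstruction to deforming $s$ to the preferred section over $C\setminus P$ lies in $H_0(C,P;\pi_{2n+2}F)$, which is zero. By \S\ref{ss:facts}, such a deformation is the required path.
\end{proof}

The conclusion persists if the $D_i$ are shrunk or slightly enlarged, as long as they contain the critical feet and no others. The noncritical boxes will not be touched again, and they are resolved in the same way for all surfaces below.

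\subsection{}
We turn to the local part, and begin by presenting the critical boxes as a movie. In a critical box, the sheets from $D_1,\dots,D_n$ have trivial braid, so we may take them to be disjoint. After a fiberwise change of coordinates they are constant. Writing $D^2=[0,1]\times[0,1]$, we may also assume that the sheet from $D_0$ is constant along three sides. The box is then the trace of a braid move in which only one strand moves.

In each $D_i$, join the critical feet in a chain by bands which match the time directions, and shrink $D_i$ to the resulting disc. The boxes and the tubular neighborhoods of the bands form a product $V\times[0,1]\subset X$. (If there are no critical boxes, use tubular neighborhoods of the $g(D_i)$.) At time $0$ we see a tangle $J_0\cup\dots\cup J_n$. For $i\ge1$ we have $g(D_i)=J_i\times[0,1]$, while $g(D_0)$ is the trace of a homotopy from $\alpha_0=J_0$ to an embedded arc $\alpha_1\subset V_\emptyset$.

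Remove open tubular neighborhoods of $g(D_1),\dots,g(D_n)$ from $X$. What remains is connected, so it is built from its intersection with $V\times[0,1]$ by attaching handles of positive index, in order. By general position the $1$-handles miss the surface and the boxes. Slide their attaching regions to $\partial V\times[0,1]$ and absorb them into $V$. Now $V$ is connected and the tangle at time $0$ is trivial. Note that $\alpha_1$ is isotopic to $\alpha_0$ in each $V_{\{i\}}$, since the critical braids are Brunnian.

The attaching circles of the $2$-handles can be pushed off a spine of $V\times\{0\}$ containing $J_1,\dots,J_n$, and from there into $V_\emptyset\times\{1\}$, missing $\alpha_1$. By general position the $2$-handles miss the boxes and meet the surface in parallel copies of their cocores. Let $V'$ be the result of surgery on $V$ along the attaching circles. Adding a thin collar, we obtain a region
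$$M=\bigl(V\times[0,1]\bigr)\ \cup\ \text{($2$-handles)}\ \cup\ \bigl(V'\times[1,2]\bigr)\ \subset\ X.$$
In $V'\times[1,2]$ the surface is a product. Its cross section consists of $\alpha_1,J_1,\dots,J_n$ and the boundary circles of the cocores. Extend each $D_i$ through the collar, and put $M_S=M\cap W_S$. Up to homotopy, $M_S$ is $V_S$ with one $2$-cell for each $2$-handle. The inclusion $M_\emptyset\to W_\emptyset$ is $2$-connected, since only handles of index three and four remain.

\subsection{}
For a cube $N_\bullet$ receiving $V_\bullet$, let $\cI(N)$ be the total fiber of the cube of spaces of paths in $N_S$ having the same ends as $\alpha_0$. Thus $\cI(N)\simeq\Omega\tfib N_\bullet$, and there are maps
$$\cI(V)\longrightarrow\cI(M)\longrightarrow\cI(W)\longrightarrow\cI(\hW).$$
The first space is homotopy discrete, because every $V_S$ is aspherical. Its components are the homotopy classes of paths in $V_\emptyset$ which become homotopic to $\alpha_0$ in each $V_{\{i\}}$. So $\alpha_0$ and $\alpha_1$ are points of it. The middle map is $1$-connected by (C), and the last is $1$-connected by Lemma~\ref{l:two}.

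Let $\mathcal F$ be the homotopy fiber of $T_{\Lambda'}\to\holim_\cV T_{\Lambda'}$ over the point defined by $g$. By Proposition~\ref{p:gather}, $x$ gives a point of $\mathcal F$. By Lemma~\ref{l:local} and \eqref{e:fiber}, a point of $\mathcal F$ amounts to a map $D_0\to\hW_\emptyset$ with the given boundary values, together with coherent homotopies in the other $\hW_S$ to the resolutions of $g$. Reading $D_0$ as a path of arcs, we find that
\begin{equation} \label{e:paths}
\mathcal F\ \simeq\ \{\text{paths in $\cI(\hW)$ from $\alpha_0$ to $\alpha_1$}\}.
\end{equation}
By the connectivity just noted, the component of $x$ is represented by a path $\xi$ in $\cI(M)$.

The point $\alpha_0\in\cI(V)$ and the path $\xi$ form a point in the homotopy fiber of $\cI(V)\to\cI(M)$ over $\alpha_1$. This fiber is the loop space of the total fiber of the $(n+1)$-cube $V_\bullet\to M_\bullet$. That cube is of the kind in Lemma~\ref{l:lasso}, with the $2$-handles as an additional color $*$. So the component in question is represented by a Brunnian word $w$ in lassos of colors $1,\dots,n,*$, based at a point of $\alpha_1$.

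Make the tails disjoint, and keep them away from the tangle and the surgery tori. Join a normal disc of $\alpha_1$, by bands along the tails, to meridian discs of the $J_i$ and of the surgery tori. This gives a disc $\Delta\subset V'$, and a thin cylinder $\Delta\times[0,1]$. Let $\Delta^\circ\subset V$ be the part of $\Delta$ outside the surgery tori, and put $\Delta^\circ_S=\Delta^\circ\cap V_S$. For a based loop $\lambda$ in $\Delta^\circ_S$, let $\alpha_1^\lambda$ be the arc obtained by making the root strand follow $\lambda$. Put $\alpha_2=\alpha_1^w\subset V_\emptyset$. Our choice of $w$ means that
\begin{equation} \label{e:xi}
\xi\ \simeq\ \xi_1\cdot\xi_2,
\end{equation}
where $\xi_1$ is a path in $\cI(V)$ from $\alpha_0$ to $\alpha_2$, and $\xi_2$ runs from $\alpha_2$ to $\alpha_1$ by contracting $w$ in $\Delta$ across the discs of color $*$.

\subsection{}
The path $\xi_1$ shows that $\alpha_2$ is homotopic to $\alpha_0$ in $V_\emptyset$. Since $w$ is Brunnian, $\alpha_2$ is isotopic to $\alpha_1$, and hence to $\alpha_0$, in each $V_{\{i\}}$. So Lemma~\ref{l:brun} applies to $\alpha_2$.

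Define a boxed surface $g'$, equal to $g$ outside $D_0$, by the following movie of the root. In $V\times[0,1]$, pass from $\alpha_0$ to $\alpha_2$ by the move and isotopy of Lemma~\ref{l:brun}. In $V'\times[1,2]$, pass from $\alpha_2$ to $\alpha_1$ by undoing the braid move $w$. The critical boxes of $g$ have been replaced by two new boxes.

\begin{prop}
The surface $g'$ is $\Lambda'$-trivial, and $[g']$ lies in the component of $x$.
\end{prop}

\begin{proof}
A nontrivial subbraid of either new box has a foot in every $D_i$ and at least one more. The extra foot lies in $D_0$ for the first box, and in a cocore for the second. The degree of such a subbraid is greater than $d$, and so lies outside $\Lambda'$. The remaining boxes are noncritical. Hence $g'$ is $\Lambda'$-trivial.

Next we compare $g$ and $g'$ over $\cV$. For nonempty $S\subset\{1,\dots,n\}$, let $Q_S$ be the space of pairs consisting of
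\begin{enumerate}
\item a path $\lambda_t$ of based loops in $\Delta^\circ_S$, for $t\in[1,2]$, ending at the constant loop;
\item an isotopy in $V_S$ from $\alpha_0$ to $\alpha_1^{\lambda_1}$, for $t\in[0,1]$.
\end{enumerate}
This space is contractible by Lemma~\ref{l:hatcher}. If $0\in S$, let $Q_S$ be a point. Each element of $Q_S$ is a movie of the root which misses the cocores and the discs $g(D_i)$ with $i\ge1$, $i\notin S$. So it defines a surface on $\Sigma\setminus D_S$ with no multiple points in $M$, naturally in $S$.

For both $g$ and $g'$, consider those resolutions over $\Sigma\setminus D_S$ of the boxes in $M$ which move only sheets from $D_0$. In the second box of $g'$, require also that the moving sheet stay over $\Delta^\circ$. These spaces are nonempty by the Brunnian conditions, and contractible since the configuration spaces of a punctured disc are aspherical. They map both to the full spaces of resolutions and to $Q_S$. We obtain a path over $\cV$ between the points defined by $g$ and $g'$. With this path, $[g']$ becomes a point of $\mathcal F$.

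It remains to locate this point under \eqref{e:paths}, which is computed in $\hL$. In a link map the sheets from $D_0$ may cross one another, and the cocores, which lie outside the $D_i$, are forgotten. With this freedom both new boxes can be filled in without deleting any $D_i$. In the first box, each root strand forms a trivial braid with the strands on $J_1,\dots,J_n$. In the second, $w$ dies when the color $*$ is erased. Over every open subset these fillings form a contractible space, which contains the resolutions that move only sheets from $D_0$. Hence $[g']$ maps to the link map given by such a filling, compatibly with the resolutions used above.

The corresponding path in $\cI(M)$ can now be read from the movie, because the deformation through the $Q_S$ keeps the root inside $V$ at all times. Over $[0,1]$ it is a path in $\cI(V)$ from $\alpha_0$ to $\alpha_2$. This path is homotopic to $\xi_1$, since $\cI(V)$ is homotopy discrete. Over $[1,2]$ it is the contraction $\xi_2$ of $w$, which is unique up to homotopy since punctured discs are aspherical. By \eqref{e:xi}, the points $[g']$ and $x$ lie in the same component of $\mathcal F$, and so in the same component of $T_{\Lambda'}$.
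\end{proof}

\noindent This completes the induction, and with it the proofs of Theorems~\ref{t:real} and~\ref{t:main}.

%
%
\section{Some Consequences}

\subsection{}
We return to the question of the introduction. For a link $\ell\subset S^3$, let $T_n(\ell)$ be the $n$-th stage for discs in the $4$-ball bounded by $\ell$. A link is {\em $C_m$-concordant} to the unlink if the two are related by concordances and clasper surgeries of degree $m$.

\begin{cor}
For $n\ge1$, the space $T_{n+1}(\ell)$ is nonempty if and only if $\ell$ is $C_{n+1}$-concordant to the unlink. For a knot $K$, the following are equivalent: the Arf invariant of $K$ vanishes; $T_3(K)$ is nonempty; $T_n(K)$ is nonempty for all $n$.
\end{cor}

\begin{proof}
Conant, Schneiderman, and Teichner \cite{cst3} show that a link bounds a Whitney tower of order $n$ exactly when it is $C_{n+1}$-concordant to the unlink. A knot bounds a tower of order two exactly when its Arf invariant vanishes, and then it bounds towers of all orders \cite{sch,cst2}. Now apply Theorem~\ref{t:main}.
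\end{proof}

\noindent Thus no finite stage detects the signature of a knot, or the Fox--Milnor condition, as an obstruction to slicing beyond the Arf invariant.

\subsection{}
Other ranges give other theorems. Let $\Sigma_1,\dots,\Sigma_k$ be closed connected oriented surfaces. A point of $\hL(\Sigma_1,\dots,\Sigma_k)$ is a homotopy coherent system of maps
$$\prod_{j\in T}\Sigma_j\longrightarrow\Conf_T(X),\qquad T\subset\{1,\dots,k\},$$
compatible with forgetting points. Its members with $|T|=1$ are maps $f_j:\Sigma_j\to X$.

\begin{cor}
Maps $f_j:\Sigma_j\to X$ are homotopic to maps with pairwise disjoint images if and only if they belong, up to homotopy, to such a system.
\end{cor}

\begin{proof}
Maps with disjoint images give a system by taking products. Conversely, take $\Lambda=\{0,1\}^k$. On a union of at most one disc from each component, embeddings are the homotopy pullback of link maps and immersions over the space of all maps. Passing to homotopy limits, the same is true of $T_\Lambda$, with $\hL$ in place of link maps. Each $f_j$ is homotopic to an immersion, so a system gives a point of $T_\Lambda$.

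By Theorem~\ref{t:real} and Lemma~\ref{l:split}, the maps are homotopic to a boxed surface in which each braid is Brunnian and has two strands $a,b$ on the same component. Deleting $a$ trivializes the braid, so the other sheets may be taken constant. Deleting $b$ also trivializes it, so the sheet of $a$ can be chosen to meet only the sheet of $b$. Distinct components are now disjoint.
\end{proof}

\begin{rem}
Schneiderman and Teichner \cite{st2} characterize pulling apart by non-repeating Whitney towers. The difficulty in their approach is to describe how the resulting obstructions depend on the choice of tower. The corollary replaces these choices by a lifting problem for configuration spaces.
\end{rem}

\subsection{}
Two matters are left open. We have compared the existence of towers, but have not written down an isomorphism taking the charges of \S\ref{s:climb} to the decorated trees of \cite{st1}. And we have treated surfaces, whereas the conjectures of \cite{ak} concern $2$-complexes. Since a $2$-complex becomes a union of discs once its $1$-skeleton is thickened, Theorem~\ref{t:real} may be a starting point for those as well.

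%
%
\end{document}
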